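\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Vanishing viscosity for hyperbolic systems with a $BV$ flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study strictly hyperbolic systems $u_t+B(x,u)_x=g(x,u)\mu$ with nonzero characteristic speeds, where $B(\cdot,u)$ is only of bounded variation and $\mu$ is a measure. When $\mu$ and the variations of the flux and of the initial datum are small, we prove $BV$ and $L^1$ stability estimates for the viscous approximations, uniformly in time and in the viscosity. The whole family of approximations converges, and the limit is the only small $BV$ weak solution whose jumps have viscous profiles. The flux may have a dense set of jumps and a Cantor part, and genuine nonlinearity is not required.
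\end{abstract}

\noindent{\bf Key words.} Vanishing viscosity, $BV$ functions, hyperbolic systems, conservation laws with discontinuous flux

\smallskip
\noindent{\bf AMS subject classifications.} Primary: 35L65; Secondary: 35B25, 35L67, 26A45

\section{Introduction}

In 2005, Bianchini and Bressan \cite{BB} proved that the solutions of
\[
u_t+f(u)_x=\eps u_{xx},\qquad u(t,x)\in\R^d,
\]
with $f$ smooth and strictly hyperbolic and with initial data of small total variation, satisfy $BV$ and $L^1$ stability estimates independent of $t$ and $\eps$, and converge as $\eps\to0$. Their proof decomposes $u_x$ along viscous travelling waves, selected by a center manifold. It has been extended to dissipative sources in \cite{Chr} and to viscosity matrices commuting with $f'$ in \cite{HJ}. Bressan and De Lellis \cite{BDL} showed that the limit is the only weak solution of small variation with admissible shocks.

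In a composite bar, a pipe with junctions or a channel with a rough bottom, the equations depend discontinuously on $x$. To treat such problems intrinsically, Crasta and De Cicco \cite{CDC} extended Vol'pert's chain rule to $B(x,u(x))$, where $u$ is a vector valued $BV$ function and $B(\cdot,u)$ has bounded variation. They used it to define entropy solutions of the scalar equation $u_t+B(x,u)_x=0$, leaving aside existence and uniqueness. The scalar theory is now well developed (see e.g.\ \cite{AKR,AP,BGS,CDC2,CDD,Mit}). It rests on the $L^1$ contraction property, which fails for systems.

For general systems in heterogeneous media, solutions have been constructed by the Glimm scheme or by front tracking, under the \emph{nonresonance} condition that no characteristic speed vanishes (see \cite{Liu,AGG,GMS}). The closest result to ours is due to Colombo, Guerra and Holle \cite{CGH}. They consider fluxes $f(k(x),u)$, where $f\in C^4$, $k$ has small variation and each field is genuinely nonlinear or linearly degenerate, with prescribed coupling conditions at the jumps of $k$. They obtain a Lipschitz semigroup and characterize its orbits by local integral estimates. As far as we know, neither uniform bounds nor convergence were available for the viscous approximations. The method of \cite{BB} does not apply, because the equation for $u_x$ contains the derivative of a measure. Nor can one add $k$ to the unknowns, since the viscosity would then diffuse the medium.

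\bigskip
In this paper we establish the vanishing viscosity theory for
\begin{equation}\label{visc}
u_t+B(x,u)_x=g(x,u)\,\mu+\eps u_{xx},\qquad u(0,\cdot)=\bar u,
\end{equation}
for any number of unknowns. The dependence of $B$ on $x$ is the one allowed in \cite{CDC}, $B(x,\cdot)$ is of class $C^{1,1}$, and $\mu$ is a measure on $\R$ which also dominates the $x$-variation of $B$. We assume strict hyperbolicity, nonresonance and smallness of $TV(\bar u)+\mu(\R)$. We show (see Theorem~\ref{main} below) that
\[
TV(u(t,\cdot))\le C\big(TV(\bar u)+\mu(\R)\big)
\]
and that, for instance when $g=0$, two solutions with different data and fluxes satisfy
\[
\|u(t)-u'(t)\|_{L^1}\le C\|\bar u-\bar u'\|_{L^1}+C\int_\R\|B(x,\cdot)-B'(x,\cdot)\|_{C^1}\,dx,
\]
with $C$ independent of $t$ and $\eps$. We then prove (see Theorem~\ref{limit}) that the solutions converge as $\eps\to0$, and that the limit is the only weak solution of small variation whose jumps have viscous profiles. The resonant case and other viscosity matrices are not treated here; without nonresonance the estimates are false (Remark~\ref{res}).

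The proof does not use travelling wave decompositions or the results of \cite{BB}. With $A=B_u(x,u)$, we diagonalize at each time the \emph{operator} $\partial_x-A$, rather than the matrix $A$. This is done by a matrix $L(t,x)$ which depends nonlocally on $u(t,\cdot)$. If $z$ solves $z_t+(Az)_x=z_{xx}$, the components of $Lz$ solve scalar equations with source
\[
L_t\,z-L_x\,(z_x-Az).
\]
Since $L$ depends on $A$ in a translation invariant way, this source is controlled by products of transversal waves and by determinants $a(x)b(y)-b(x)a(y)$ of waves of the same family. Both are integrable in space and time. The construction of $L$ needs only $A$ to be uniformly close to a constant matrix, which is why rough fluxes can be handled.

Several ingredients come from earlier work. Diagonalization through a Riccati equation is classical in the theory of exponential dichotomies \cite{Cop}, and approximate diagonalizations have been used for viscous shocks since \cite{Goo}. Our interaction estimates are two-point variants of the transversal and area estimates of \cite{BB}, from which we also take the homotopy argument for stability. Subtracting a steady wave from $u_x$ is in the spirit of \cite{Liu}. The convergence proof uses the local comparisons of \cite{Bre} at Lebesgue times of the total variation, as in \cite{BDL,BG}.

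Section 2 contains the assumptions and Section 3 two linear lemmas. The main theorems are proved in Sections 4 and 5. In Section 6 we compare our admissibility condition with the Rankine--Hugoniot and entropy conditions, and in Section 7 we give two examples.

\section{Media of bounded variation}

We fix a real matrix $\Lambda={\rm diag}(\lambda_1,\dots,\lambda_d)$ whose diagonal entries are distinct and nonzero, and a number $K\ge1$. Unless otherwise stated, constants depend only on $\Lambda$ and $K$. We write $\|\cdot\|_1$ for the norm of $L^1(\R)$, $*$ for convolution in space and $\Gamma_t$ for the heat kernel. Functions of bounded variation on $\R$ are taken right continuous and need not be integrable (see \cite{AFP} for the general theory). We set
\[
\cV(\delta):=\{u:\R\to\R^d:\ |u(-\infty)|+TV(u)\le\delta\},\qquad
\|h\|_{C^1}:=\sup_{\R^d}\,(|h|+|h_u|).
\]

A \emph{medium} is a triple $(B,g,\mu)$, where $B,g:\R\times\R^d\to\R^d$ are Borel functions and $\mu$ is a finite positive measure on $\R$, such that
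\begin{enumerate}
\item[(A1)] $B(x,\cdot)\in C^1$, $|B_u|\le K$ and $|B_u(x,u)-B_u(x,v)|\le K|u-v|$;
\item[(A2)] $\|B(y,\cdot)-B(x,\cdot)\|_{C^1}\le\mu(]x,y])$ whenever $x<y$;
\item[(A3)] $|g|\le1$ and $|g(x,u)-g(x,v)|\le|u-v|$.
\end{enumerate}
It belongs to the class $\cM(\delta)$ if in addition
\begin{enumerate}
\item[(A4)] $\mu(\R)\le\delta$ and $|B_u(x,0)-\Lambda|\le\delta$ for every $x$.
\end{enumerate}
We denote by $\cN$ the countable set of atoms of $\mu$.

\begin{remark}
Locally in $u$, condition (A2) follows from the hypotheses of the chain rule in \cite{CDC}. The global bounds in $u$ are only a convenience. A system defined near a state $u_*$, such that $B_u(-\infty,u_*)$ has real, distinct and nonzero eigenvalues, is put in the above form by an affine change of unknown and a cut-off, at the price of multiplying $\mu$ by a constant. Our solutions stay in the region where the cut-off has no effect.
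\end{remark}

If $|h(y,v)-h(x,w)|\le a|v-w|+\nu(]x,y])$ for $x<y$ and for $v,w$ in the range of a $BV$ function $u$, then
\begin{equation}\label{chain}
|D[h(\cdot,u)]|\le a|Du|+\nu .
\end{equation}
This weak form of the chain rule follows directly from the definition of pointwise variation.

A solution of (\ref{visc}) is a function, bounded on bounded time intervals and continuous for $t>0$, such that
\begin{equation}\label{mild}
u(t)=\Gamma_{\eps t}*\bar u+\int_0^t\Big[\Gamma_{\eps(t-s)}*\big(g(\cdot,u(s))\mu\big)-\partial_x\Gamma_{\eps(t-s)}*B(\cdot,u(s))\Big]ds .
\end{equation}
Since $\|\Gamma_t\|_\infty+\|\partial_x\Gamma_t\|_1\le Ct^{-1/2}$, the contraction principle gives a unique global solution $u(t)=S^\eps_t\bar u$ for every bounded $\bar u$. For fixed $\eps$, its local modulus of continuity in $t>0$ is controlled by bounds on $\bar u$, $B(\cdot,u)$ and $\mu(\R)$. The classes $\cM(\delta)$ and $\cV(\delta)$ are invariant under dilations of $x$, so the change of variables $(t,x)\mapsto(t/\eps,x/\eps)$ reduces (\ref{visc}) to the case $\eps=1$.

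\begin{lemma}\label{loc}
There exist $\beta>K$ and $C$ with the following property. Let $u,u'$ solve (\ref{visc}) for two media whose measures have mass at most $1$, with data bounded by $1$. If $B=B'$, $g\mu=g'\mu'$ and $\bar u=\bar u'$ on an open interval $I$, then
\[
\|u(t)-u'(t)\|_{L^1(I_t)}\le C\eps,\qquad I_t:=\{x:\ {\rm dist}(x,\R\setminus I)>\beta t\}.
\]
\end{lemma}

\begin{proof}
Take $\eps=1$. Let $\rho(x)=\exp\min\{{\rm dist}(x,\R\setminus I),R\}$, and let $E$ be the supremum of $e^{-\beta t}\rho\,|u-u'|$ over $]0,T]\times\R$. Outside $I$ we have $\rho=1$ and $|B-B'|\le2$. Moreover $\rho(x)\le e^{|x-y|}\rho(y)$ and $\|e^{|x|}\Gamma_t\|_\infty+\|e^{|x|}\partial_x\Gamma_t\|_1\le Ct^{-1/2}e^{2t}$. Hence (\ref{mild}) gives
\[
E\le C+C(E+1)\int_0^\infty t^{-1/2}e^{(2-\beta)t}\,dt .
\]
For large $\beta$ we get $E\le C$ for all $R,T$. We let $R\to\infty$ and integrate over $I_t$.
\end{proof}

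\section{Diagonalization and interaction estimates}

In this section we prove the two linear results on which Theorem~\ref{main} is based. Let
\[
\kappa:=\tfrac14\min\{1,\ |\lambda_i|,\ |\lambda_i-\lambda_j|\ (i\ne j)\},\qquad \omega(x):=e^{-\kappa|x|}.
\]
A smooth function of $(t,x)$ is called \emph{regular} if it decays exponentially in $x$, together with each of its derivatives, uniformly on bounded time intervals.

\begin{lemma}\label{gauge}
There exists $\theta\in\,]0,\kappa]$ with the following property. Let $A(t,x)$ be a smooth matrix on $[0,T]\times\R$, with bounded derivatives and $|A-\Lambda|\le\theta$, and let $\cD:=\partial_x-A$.
\begin{itemize}
\item[(i)] For regular $h$, the equation $\cD r=h$ has a unique bounded solution $r=\cD^{-1}h$. It is regular, and $|r|\le C\,\omega*|h|$.
\item[(ii)] There are smooth matrices $L$ and $\widetilde\Lambda={\rm diag}(\ell_1,\dots,\ell_d)$, with bounded derivatives and depending at time $t$ only on $A(t,\cdot)$, such that $|L-I|\le1/2$, $|\ell_i-\lambda_i|\le\kappa/2$ and
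\begin{equation}\label{conj}
L\,\cD z=(\partial_x-\widetilde\Lambda)(Lz)\qquad\text{for every smooth }z .
\end{equation}
Moreover $\|\widetilde\Lambda_x(t)\|_1\le C\|A_x(t)\|_1$ and, for all $p,q\in\R$ and all $(t,x)$,
\begin{equation}\label{direc}
|pL_t+qL_x|(t,x)\le C\int\omega(x-y)\,|pA_t+qA_x|(t,y)\,dy .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
If $|\lambda|\ge4\kappa$ and $h$ is bounded, the scalar equation $r'-\lambda r=h$ has a unique bounded solution, and $|r|\le\omega^4*|h|$. Since $\omega^4*\omega\le C\omega$, iteration shows that, for small $\theta$ and bounded $a,b\ge0$,
\begin{equation}\label{neum}
a\le C\omega^4*(\theta a+b)\quad\Longrightarrow\quad a\le C'\omega*b .
\end{equation}

Write $A=\Lambda+E$. The equation in (i) reads $r_x-\Lambda r=Er+h$. For each $t$ it is solved by contraction in the space of bounded continuous functions, and (\ref{neum}) gives the estimate.

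Identity (\ref{conj}) means $L_x=\widetilde\Lambda L-LA$. We look for $L=I+M$, where $M$ has zero diagonal, and we put $\widetilde\Lambda:=\Lambda+{\rm diag}(LE)$, where ${\rm diag}$ denotes the diagonal part. The equation becomes
\begin{equation}\label{ricc}
M_x-(\Lambda M-M\Lambda)=H(M,E):={\rm diag}(LE)\,L-LE .
\end{equation}
The matrix $H$ has zero diagonal, and $(\Lambda M-M\Lambda)_{ij}=(\lambda_i-\lambda_j)M_{ij}$. For $|M|\le1$ we have $|H|+|H_M|\le C\theta$ and $|H_E|\le C$. Hence (\ref{ricc}) is also solved by contraction, with $|M|\le C\theta$.

By the implicit function theorem, both fixed points depend smoothly on $E(t,\cdot)$ and $h(t,\cdot)$ in the uniform norm. They also commute with translations of $x$. So $r$ and $M$ are smooth in $(t,x)$, with bounded derivatives. Differentiating $\cD r=h$, we see by induction that $r$ is regular. Applying $\partial=p\partial_t+q\partial_x$ to (\ref{ricc}) we get $|\partial M|\le C\omega^4*(\theta|\partial M|+|\partial A|)$, and (\ref{direc}) follows from (\ref{neum}). Finally, $|\widetilde\Lambda_x|\le C(|L_x|+|A_x|)$.
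\end{proof}

For scalar functions $a,b$ of $(t,x)$ we write $(a\otimes b)(t,x,y):=a(t,x)b(t,y)$ and $a\wedge b:=a\otimes b-b\otimes a$.

\begin{lemma}\label{inter}
Let $\ell_1,\dots,\ell_d$ be smooth on $[t_0,T]\times\R$, with bounded derivatives, $|\ell_i-\lambda_i|\le\kappa/2$ and $\|\partial_x\ell_i(t)\|_1\le1$. Define
\begin{gather*}
N_i(a):=\|a(t_0)\|_1+\int_{t_0}^T\|a_t+(\ell_ia)_x-a_{xx}\|_1\,dt,\\
[W]:=\int_{t_0}^T\!\!\iint\omega(x-y)\big(|W|+|W_x|+|W_y|\big)\,dx\,dy\,dt .
\end{gather*}
Then, for regular $a,b$ and with $C$ independent of $t_0$ and $T$,
\begin{itemize}
\item[(i)] $[a\otimes b]\le CN_i(a)N_j(b)$ if $i\ne j$;
\item[(ii)] $[a\wedge b]\le CN_i(a)N_i(b)$;
\item[(iii)] for every $s\in[t_0,T]$ and $y\in\R$,
\[
\|a(s)\|_1+\int_{t_0}^T|a(t,y)|\,dt+\int_{t_0}^T\!\!\int\omega(x-y)\big(|a|+|a_x|\big)\,dx\,dt\le CN_i(a).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The usual $L^1$ estimate for scalar equations gives $\|a(s)\|_1\le N_i(a)$. Let $W=a\otimes b$ in case (i), and $W=a\wedge b$, $j=i$ in case (ii). Put $N=N_i(a)N_j(b)$ and $V=(\ell_i(t,x),\ell_j(t,y))$. Then
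\[
W_t+{\rm div}(VW)-\Delta W=\Phi,\qquad \|W(t_0)\|_{L^1(\R^2)}+\|\Phi\|\le CN,
\]
where $\|\cdot\|$ is the norm of $L^1([t_0,T]\times\R^2)$. By Kato's inequality,
\begin{equation}\label{kato}
|W|_t+{\rm div}(V|W|)-\Delta|W|\le|\Phi| .
\end{equation}
We test (\ref{kato}) with a bounded function $\psi(x-y)\ge0$. In case (i), assuming for instance $\lambda_i>\lambda_j$, we have $\ell_i(t,x)-\ell_j(t,y)\ge3\kappa$, and we take $\psi(r)=\int_r^\infty\omega$. In case (ii) we have $|\ell_i(t,x)-\ell_i(t,y)|\le\kappa$, and we take $\psi=(1-\omega)/\kappa$. In both cases
\[
\big(\ell_i(t,x)-\ell_j(t,y)\big)\psi'+2\psi''\le-\kappa\,\omega\qquad\text{for }x\ne y .
\]
In case (ii), $\psi''$ also contains a Dirac mass at the origin. It does not contribute, because $W$ is continuous and vanishes for $x=y$. We conclude that $\|\omega W\|\le CN$, where $\omega=\omega(x-y)$.

To estimate $\nabla W$, we add $RW$ to both sides of the equation and use Duhamel's formula with the kernel $e^{-Rt}\Gamma_t$ on $\R^2$. Under a translation by $X\in\R^2$ the weight changes at most by a factor $e^{|X|}$. Therefore
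\[
\|\omega\nabla W\|\le c_R\big(CN+R\|\omega W\|+\|\omega\,{\rm div}(VW)\|\big),\qquad
c_R:=\int_0^\infty\!\!\int_{\R^2}e^{|X|-Rt}|\nabla\Gamma_t|\,dX\,dt .
\]
For fixed $t,y$ we have
\[
\int|\partial_x\ell_i|\,\omega|W|\,dx\le\sup_x\omega|W|\le\int\omega(|W|+|W_x|)\,dx,
\]
and similarly with $x$ and $y$ exchanged. Thus $\|\omega\,{\rm div}(VW)\|\le C(\|\omega W\|+\|\omega\nabla W\|)$. Since $c_R\to0$ as $R\to\infty$, the last term can be absorbed, and (i), (ii) follow.

The last integral in (iii) is estimated by the same argument in one space variable, with $W=a$, with $y$ fixed and with $\ell_j$ replaced by $0$. Here we use $\lambda_i\ne0$. The remaining term is controlled by $|a(t,y)|\le\int\omega(x-y)(|a|+|a_x|)\,dx$.
\end{proof}

\section{Uniform estimates in $BV(\R;\R^d)$}

\begin{theorem}\label{main}
There exist $\delta_0>0$ and $C$, depending only on $\Lambda$ and $K$, such that the following holds. Let $(B,g,\mu)\in\cM(\delta_0)$, $\bar u\in\cV(\delta_0)$, $\eps>0$ and $\sigma:=TV(\bar u)+\mu(\R)$. Then the solution of (\ref{visc}) satisfies, for all $t,s\ge0$ and $x\in\R$,
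\begin{gather}
TV(u(t,\cdot))+TV\big(u(\cdot,x);\,]0,\infty[\,\big)\le C\sigma,\label{bv}\\
\|u(t)-u(s)\|_1\le C\sigma\big(|t-s|+\sqrt\eps\,|\sqrt t-\sqrt s|\big).\label{time}
\end{gather}
If $u'$ is the solution corresponding to $(B',g',\mu)\in\cM(\delta_0)$ and $\bar u'\in\cV(\delta_0)$, then
\begin{equation}\label{stab}
\|u(t)-u'(t)\|_1\le C\Big(\|\bar u-\bar u'\|_1+\int_\R\|B(x,\cdot)-B'(x,\cdot)\|_{C^1}\,dx+t\,\mathcal E\Big),
\end{equation}
where $\mathcal E:=0$ if $g=g'=0$, and $\mathcal E:=\sup|B-B'|+\int\sup_u|g-g'|\,d\mu$ otherwise.
\end{theorem}

\begin{remark}\label{res}
Nonresonance cannot be dropped. If $\lambda_1=0$, $B=\Lambda u+\delta\chi_{[0,\infty[}(x)e_1$ and $g=\bar u=0$, then as $\eps\to0$ the first component of $u(t)$ tends to $-\delta t$ times a Dirac mass. At resonance the total variation can become infinite even for bounded solutions of scalar equations \cite{ADGG}.
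\end{remark}

\begin{remark}
If $\mu=0$, nonresonance is achieved by passing to a moving frame. Thus the theorem contains the estimates of \cite{BB} for systems in conservation form.
\end{remark}

\noindent{\bf Proof of Theorem \ref{main}.}
There are six steps. After a regularization (Step 1) and a short time analysis (Step 2), we replace $u_x$ by a function which solves the linearized equation up to an integrable error (Step 3). Step 4 contains the basic quadratic estimate. We deduce (\ref{bv}) and (\ref{time}) in Step 5, and (\ref{stab}) in Step 6.

\medskip\noindent{\sc Step 1.}
We may take $\eps=1$. Given $k\ge1$, replace $B$ and $\bar u$ on the half-lines $\pm x>k$ by their limits at $\pm\infty$, set $g=0$ for $|x|\ge k$, and move the mass of $\mu$ on these half-lines to $\pm k$. Then mollify $B$, $g\mu$, $\mu$ and $\bar u$ at scale $1/k$ in all their variables. The corresponding solutions are equibounded on bounded time intervals and locally equicontinuous for $t>0$, and each of their limits satisfies (\ref{mild}). So they converge to $u$ locally uniformly in $t>0$.

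The left-hand sides of (\ref{bv})--(\ref{stab}) are lower semicontinuous under this convergence. The right-hand sides do not increase under the regularization; note that, if that of (\ref{stab}) is finite, the two problems have the same limits at $\pm\infty$. Hence it suffices to consider
\[
u_t+B(x,u)_x=G(x,u)+u_{xx},
\]
where $B,G,\bar u$ are smooth with bounded derivatives, $B_x,G,\bar u_x$ have compact support in $x$, (A1) holds, $|B_u(x,0)-\Lambda|\le2\delta_0$, and
\[
|B_x|,\ |B_{ux}|,\ |G|,\ |G_u|\le m(x),\qquad\|m\|_1=\mu(\R).
\]
Here $B_x$ is the partial derivative at fixed $u$. The solution is now smooth, $u_x$ and $u_t$ are regular, and $u(t,-\infty)=\bar u(-\infty)$. We set
\[
A:=B_u(x,u),\qquad\cD:=\partial_x-A,\qquad\cP z:=z_t-(\cD z)_x,\qquad w:=u_t,
\]
so that
\begin{equation}\label{eqw}
w=\cD u_x-B_x+G,\qquad\cP w=G_uw .
\end{equation}

\medskip\noindent{\sc Step 2.}
We work on $[0,\tau]$ with $\tau\le t_0$, where $t_0\le1$ is a small constant. We have $u_t-u_{xx}=H:=G-B_x-Au_x$, and $\|H\|_1\le K\|u_x\|_1+2\sigma$. Duhamel's formula gives $\|u_x(t)\|_1\le\sigma+C\sqrt{t_0}\sup_{s\le t}\|H(s)\|_1$. Hence $\|u_x(t)\|_1\le C\sigma$ for $t\le t_0$.

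Let $z$ be a regular solution of
\begin{equation}\label{lin}
\cP z=G_uz+F .
\end{equation}
On $[0,\tau]\times\R$ consider the spaces $X=L^1$, $Y=L^\infty_xL^1_t$ and $Z=L^\infty_tL^1_x$. Since $z_t-z_{xx}=-(Az)_x+G_uz+F$ and $\|G_uz\|_X\le\delta_0\|z\|_Y$, Young's inequality gives, in each of the three norms,
\[
\|z\|\le\|\Gamma_t*z(0)\|+C\sqrt\tau\,\|z\|+\|\Gamma\|\big(\delta_0\|z\|_Y+\|F\|_X\big).
\]
Here $\|\Gamma\|_X=\tau$ and $\|\Gamma\|_Y,\|\Gamma\|_Z\le1$. Using this first in $Y$ and then in $Z$, with $t_0$ and $\delta_0$ small, we obtain for $t\le t_0$
\begin{equation}\label{linest}
\|z(t)\|_1\le C\|z(0)\|_1+C\int_0^t\|F(s)\|_1\,ds .
\end{equation}
For $z=w$ we have $F=0$ and $\Gamma_t*w(0)=\partial_x\Gamma_t*\bar u_x+\Gamma_t*H(0)$. As $\|\partial_x\Gamma\|_Y\le1/2$ and $\|\partial_x\Gamma\|_X\le C\sqrt\tau$, we find $\|w\|_Y\le C\sigma$ and $\|w\|_X\le C\sigma\sqrt\tau$. In particular $\|w(s)\|_1\le C\sigma/\sqrt\tau$ for some $s<\tau$, and we can apply (\ref{linest}) starting from time $s$. In conclusion,
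\begin{equation}\label{short}
\|u_x(t)\|_1+\sqrt t\,\|w(t)\|_1+\sup_x\int_0^{t_0}|w(s,x)|\,ds\le C\sigma\qquad(t\le t_0).
\end{equation}

\medskip\noindent{\sc Step 3.}
Fix a small constant $\rho$, let $\delta_0$ be much smaller than $\rho$, and let $T\ge t_0$ be such that
\begin{equation}\label{boot}
\|u_x(t)\|_1\le\rho\qquad\text{for }t\le T .
\end{equation}
Then $|A-\Lambda|+\|A_x(t)\|_1\le C\rho$. We choose $\rho$ so that Lemma~\ref{gauge} applies on $[0,T]$ and the resulting speeds $\ell_i$ satisfy the hypotheses of Lemma~\ref{inter}. For a regular vector function $z$ put $N(z):=\sum_iN_i((Lz)_i)$. By (\ref{conj}) and Lemma~\ref{inter}(iii),
\begin{equation}\label{ctrl}
\|z(s)\|_1+\int_{t_0}^T|z(t,y)|\,dt+\int_{t_0}^T\!\!\int\omega(x-y)|\cD z|\,dx\,dt\le CN(z)
\end{equation}
for all $s\in[t_0,T]$ and $y\in\R$.

Let $h(x,u)$ be smooth, compactly supported in $x$, with $|h|+|h_u|\le\hat h(x)$, and let $r=\cD^{-1}[h(\cdot,u)]$. Then $\cD r_t=A_tr+h_uw$ and $|A_t|\le K|w|$. Lemma~\ref{gauge}(i) therefore gives, for every interval $J\subset[0,T]$,
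\begin{equation}\label{corr}
|r|\le C\,\omega*\hat h,\qquad\int_J\|r_t\|_1\,dt\le C\|\hat h\|_1\,\sup_x\int_J|w|\,dt .
\end{equation}
We take $h=B_x-G$ and define $v:=u_x-r$. By (\ref{eqw}),
\begin{equation}\label{eqv}
\cD v=w,\qquad\cP v=-r_t .
\end{equation}
Moreover, with $\widetilde m:=C(m+\omega*m)$, which does not depend on $t$,
\begin{equation}\label{dA}
A_t=B_{uu}w,\qquad|A_x-B_{uu}v|\le\widetilde m,\qquad\|\widetilde m\|_1\le C\delta_0 .
\end{equation}

\medskip\noindent{\sc Step 4.}
Let $n:=N(v)+N(w)$. We claim that every regular $z$ satisfies
\begin{equation}\label{key}
N(z)\le C\|z(t_0)\|_1+C\int_{t_0}^T\|\cP z\|_1\,dt+C(n+\delta_0)N(z).
\end{equation}
Let $\zeta=Lz$. By (\ref{conj}),
\begin{equation}\label{zeta}
\zeta_t+(\widetilde\Lambda\zeta)_x-\zeta_{xx}=(Lz)_t-(L\,\cD z)_x=L\,\cP z+L_tz-L_x\cD z .
\end{equation}
Define the matrix
\[
Q_z(t,x,y):=z(t,x)\,w(t,y)^{\top}-\cD z(t,x)\,v(t,y)^{\top}.
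\]
Fix $(t,x)$, apply (\ref{direc}) with the constants $p=z_k(t,x)$, $q=-(\cD z)_k(t,x)$, and sum over $k$. In view of (\ref{dA}) we get
\begin{equation}\label{source}
|L_tz-L_x\cD z|(t,x)\le C\int\omega(x-y)\Big(|Q_z(t,x,y)|+|\cD z(t,x)|\,\widetilde m(y)\Big)dy .
\end{equation}
By (\ref{ctrl}), the integral over $[t_0,T]\times\R$ of the part containing $\widetilde m$ is at most $C\delta_0N(z)$.

For the other part, let $a=Lv$ and $b=Lw$. By (\ref{conj}) and (\ref{eqv}), $b_i=(\partial_x-\ell_i)a_i$. Omitting $t$, the entries of $L(x)Q_zL(y)^\top$ are
\[
Q_{ij}=\zeta_i(x)\,b_j(y)-\big(\partial_x\zeta_i-\ell_i\zeta_i\big)(x)\,a_j(y).
\]
A direct computation shows that
\begin{align*}
Q_{ij}&=\big(\partial_y-\ell_j(y)-\partial_x+\ell_i(x)\big)(\zeta_i\otimes a_j),\\
Q_{ii}&=\zeta_i\wedge b_i-\big(\partial_x-\ell_i(x)\big)(\zeta_i\wedge a_i).
\end{align*}
We use the first identity and Lemma~\ref{inter}(i) for $i\ne j$, and the second one and Lemma~\ref{inter}(ii) for $i=j$. This yields
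\begin{equation}\label{Qest}
\int_{t_0}^T\!\!\iint\omega(x-y)|Q_z|\,dx\,dy\,dt\le C\,n\,N(z).
\end{equation}
Now (\ref{key}) follows from (\ref{zeta}), (\ref{source}) and (\ref{Qest}).

\medskip\noindent{\sc Step 5.}
We apply (\ref{key}) to $v$ and $w$. By (\ref{short}) and (\ref{corr}), $\|v(t_0)\|_1+\|w(t_0)\|_1\le C\sigma$. By (\ref{eqw}) and (\ref{ctrl})--(\ref{eqv}),
\[
\int_{t_0}^T\big(\|\cP v\|_1+\|\cP w\|_1\big)dt\le C\delta_0\,n .
\]
For small $\delta_0$ we obtain $n\le C_1\sigma+C_1n^2$. The quantity $n$ is continuous in $T$, and $n\le C_1\sigma$ when $T=t_0$. If $4C_1^2\sigma<1$, it follows that $n\le2C_1\sigma$ as long as (\ref{boot}) holds. But then $\|u_x\|_1\le\|v\|_1+\|r\|_1\le C\sigma<\rho$ on $[t_0,T]$. Hence (\ref{boot}) and $n\le2C_1\sigma$ hold for every $T$. Together with (\ref{short}) and (\ref{ctrl}), this proves (\ref{bv}) and (\ref{time}).

If $z$ solves (\ref{lin}), then $\int_{t_0}^T\|G_uz\|_1\,dt\le C\delta_0N(z)$. This term and the last one in (\ref{key}) can be absorbed. Therefore (\ref{linest}) holds for all $t\ge0$.

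\medskip\noindent{\sc Step 6.}
Interpolate linearly between $(B,G,\bar u)$ and $(B',G',\bar u')$, and denote by a dot the derivative with respect to the parameter. All the intermediate problems satisfy the assumptions of Step 1. For each of them $\dot u$ is regular and
\[
\cP\dot u=G_u\dot u+\dot G-\big(\dot B(x,u)\big)_x .
\]
Let now $r=\cD^{-1}[\dot B(\cdot,u)]$. Then $z=\dot u-r$ solves (\ref{lin}) with $F=\dot G+G_ur-r_t$. By (\ref{corr}) and (\ref{bv}),
\[
\sup_t\|r(t)\|_1+\int_0^\infty\|r_t\|_1\,dt\le C\int\|\dot B(x,\cdot)\|_{C^1}dx .
\]
Since $|r|\le C\sup|\dot B|$, we also have $\|\dot G+G_ur\|_1\le C\mathcal E$. Thus (\ref{linest}) bounds $\|\dot u(t)\|_1$ by the right-hand side of (\ref{stab}). Integration with respect to the parameter completes the proof.\qed

\bigskip
The following consequence of (\ref{Qest}) will be used to find the profiles of shocks.

\begin{corollary}\label{area}
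In Theorem~\ref{main} let $\eps=1$ and $\mu=0$, so that $B=f(u)$. Let $|c|\le K$ and $\Psi:=(u,\,f(u)-cu-u_x)$. For every mollifier $\varrho\in C_c^\infty(\R)$ and every $\chi\in C^1(\R^{2d})$ there is $C_{\chi,\varrho}$ such that
\[
\Big|\iint\chi(\varrho*\Psi)\,(\varphi_xu_t-\varphi_tu_x)\,dx\,dt\Big|\le C_{\chi,\varrho}\|\varphi\|_\infty\qquad\forall\varphi\in C^1_c(]1,\infty[\times\R).
\]
\end{corollary}

\begin{proof}
Consider first the regularized problem of Step 1, where now $v=u_x$. Each of the two components of $\Psi$ has $x$-derivative $z$ and $t$-derivative $\cD z$, with $z=v$ and $z=-w-cv$ respectively. After an integration by parts, the left-hand side is bounded by $C_{\chi,\varrho}\|\varphi\|_\infty$ times the integrals in (\ref{Qest}) for these two choices of $z$. These are bounded by Step 5. The estimate passes to the limit, because $\varrho*\Psi$ converges locally uniformly and $u_t,u_x$ converge weakly as measures.
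\end{proof}

\section{The vanishing viscosity limit}

Fix $\delta_1\le\delta_0/6$ so small that, for media in $\cM(\delta_1)$, the maps $S^\eps_t$ send $\cV(\delta_1)$ into $\cV(\delta_0/6)$. In this section the medium belongs to $\cM(\delta_1)$. By the choice of $\delta_0$ we have $|B_u-\Lambda|\le\theta$ for $|u|\le\delta_0$, so $B(x,\cdot)$ is one to one on this ball.

\begin{definition}\label{weak}
A \emph{weak solution} is a map $u:[0,T]\to\cV(\delta_1)$, continuous in $L^1_{\rm loc}$, such that
\begin{equation}\label{hyp}
u_t+B(x,u)_x=\tilde g\,\mu
\end{equation}
in the sense of distributions, for some Borel function $\tilde g(t,x)$ with $|\tilde g|\le1$ and $\tilde g(t,x)=g(x,u(t,x))$ for $x\notin\cN$. When $g=0$ we require $\tilde g=0$.
\end{definition}

By (\ref{chain}), a weak solution is Lipschitz continuous in time for the $L^1$ distance, and it is locally $BV$ in $(t,x)$. A \emph{front} $(u_-,u_+,c)$ is the function $U(t,x)=u_\pm$ for $\pm(x-ct)>0$. For a.e.\ $t$ and \emph{every} $\xi$ there is a front $U$, with $u_\pm=u(t,\xi_\pm)$, such that
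\begin{equation}\label{blow}
u(t+h,\xi+h\,\cdot)\to U(1,\cdot)\quad\text{in }L^1_{\rm loc}\quad\text{as }h\to0^+ .
\end{equation}
Indeed, outside an $\mathcal H^1$-negligible set, whose projection on the time axis is negligible, the blow-ups of $u$ converge to a function which is constant on each side of a line \cite[Theorem 3.78]{AFP}. They are equi-Lipschitz in time, so they converge at every time and the limit is a front.

We take $c=0$ if $u_-=u_+$. We may also take $c=0$ if $\xi\in\cN$, since $u$ has traces on each of these countably many vertical lines \cite[Theorem 3.77]{AFP}. If $\xi\notin\cN$, the blow-up of (\ref{hyp}) gives $F(u_+)=0$, where
\begin{equation}\label{defF}
F(v):=B(\xi,v)-B(\xi,u_-)-c\,(v-u_-).
\end{equation}
In all cases $|c|\le K<\beta$. From now on, a front at $\xi$ is understood to have these properties and to satisfy $U(0)\in\cV(\delta_1)$.

\begin{definition}
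A front at $\xi$ is \emph{admissible} in the following cases.
\begin{enumerate}
\item[(E1)] $\xi\notin\cN$, and there is a curve $\gamma$ from $u_-$ to $u_+$, parametrized by arc length and of length at most $\delta_1-|u_-|$, such that $F(\gamma)=|F(\gamma)|\,\gamma'$ a.e.
\item[(E2)] $\xi\in\cN$, and there is a continuous $P\in\cV(\delta_1)$ with $P(\pm\infty)=u_\pm$ and
\begin{gather*}
P'=B(\xi_\pm,P)-B(\xi_\pm,u_\pm)\quad\text{for }\pm x>0,\\
B(\xi_+,u_+)-B(\xi_-,u_-)=g(\xi,P(0))\,\mu(\{\xi\}).
\end{gather*}
\end{enumerate}
A weak solution is \emph{admissible} if, for a.e.\ $t$, all its fronts are admissible.
\end{definition}

Condition (E1) asks for a chain of viscous profiles: $\gamma$ follows the orbits of $P'=F(P)$ and moves freely among the rest points. Condition (E2) asks for a standing profile at the interface.

\begin{theorem}\label{limit}
There exists $\delta_2\in\,]0,\delta_1]$, depending only on $\Lambda$ and $K$, such that the following holds. For every medium in $\cM(\delta_2)$ and every $\bar u\in\cV(\delta_2)$ there is an admissible weak solution $u$, defined for all $t\ge0$, with $u(0)=\bar u$ and
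\begin{equation}\label{conv}
\lim_{\eps\to0}\ \sup_{t\le T}\|S^\eps_t\bar u-u(t)\|_1=0\qquad\text{for every }T .
\end{equation}
Every admissible weak solution with datum $\bar u$ coincides with $u$. Moreover $TV(u(t))\le C\sigma$, and the limits satisfy (\ref{time}) with $\eps=0$ and (\ref{stab}).
\end{theorem}

\noindent{\bf Proof of Theorem \ref{limit}.}
In Steps 1 and 2 we freeze the medium at a point and introduce the attainable fronts. In Steps 3 and 4 we prove the theorem with ``attainable'' in place of ``admissible''. The two notions are compared in Steps 5--7.

\medskip\noindent{\sc Step 1.}
If $\bar u,\bar v\in\cV(\delta_0/6)$ and $I$ is an interval, the function equal to $\bar u$ on $I$ and to $\bar v$ elsewhere lies in $\cV(\delta_0)$. So Lemma~\ref{loc} and (\ref{stab}) give
\begin{equation}\label{locstab}
\|S^\eps_t\bar u-S^\eps_t\bar v\|_{L^1(I_t)}\le C\|\bar u-\bar v\|_{L^1(I)}+C\eps .
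\end{equation}

The medium \emph{frozen at $\xi$} has flux $B(\xi_\pm,u)$ for $\pm x>0$, and source $g(\xi,u)\mu(\{\xi\})$ concentrated at $x=0$. Let $S^{\xi,\eps}$ be its semigroup. If $\bar u\in\cV(\delta_1)$ and $U_0=\bar u(\xi_\pm)$ for $\pm x>0$, we claim that
\begin{equation}\label{frozen}
\int_{-\beta h}^{\beta h}\big|S^\eps_h\bar u(\xi+x)-S^{\xi,\eps}_hU_0(x)\big|\,dx\le o(h)+C\eps\qquad\text{as }h\to0,
\end{equation}
with $o(h)$ independent of $\eps$.

Take $\xi=0$, $I=\,]-2\beta h,2\beta h[$ and $\alpha=\mu(I\setminus\{0\})=o(1)$. Consider the problem whose medium and datum are the original ones on $I$ and the frozen ones elsewhere. By Lemma~\ref{loc}, its solution is within $C\eps$ of $S^\eps_h\bar u$ in $L^1(I_h)$. This medium and the frozen one belong to $\cM(\delta_0)$ with a common measure, namely the restriction of $\mu$ to $I$ plus a mass $\alpha$ at each endpoint. For these two problems the right-hand side of (\ref{stab}) at time $h$ is at most $o(h)+Ch\alpha$. This proves (\ref{frozen}).

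\medskip\noindent{\sc Step 2.}
For a front $U$ at $\xi$, put $\phi(T):=\|S^{\xi,1}_TU(0)-U(T)\|_1$. By scaling,
\[
\|S^{\xi,\eps}_hU(0)-U(h)\|_1=\eps\,\phi(h/\eps).
\]
Comparing with constant solutions by Lemma~\ref{loc}, we see that the region $|x|>\beta h$ contributes at most $C\eps$ to this norm. We call $U$ \emph{attainable} if $\phi(T)/T\to0$ as $T\to\infty$.

It suffices for this that $\liminf\phi(T)/T=0$. Indeed, either $U$ is stationary or the frozen system is translation invariant, so $\|S^{\xi,1}_TU(kT)-U((k+1)T)\|_1=\phi(T)$ for all $k$. A telescopic sum and (\ref{stab}) give $\phi(kT)\le Ck\,\phi(T)$. With (\ref{time}), this yields $\limsup_{t\to\infty}\phi(t)/t\le C\phi(T)/T$ for every $T>0$.

\medskip\noindent{\sc Step 3.}
We prove that, for any medium in $\cM(\delta_1)$, (\ref{conv}) holds for every weak solution $u$ on $[0,T]$ whose fronts are attainable for a.e.\ $t$, with $\bar u=u(0)$.

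Put $E_\eps(t,h):=h^{-1}\|S^\eps_hu(t)-u(t+h)\|_1$. For $\eps\le h$ we have $E_\eps\le C$ by (\ref{time}). We form a telescopic sum along the times $\tau+kh$, use (\ref{stab}) and average over $\tau\in[0,h]$. This gives
\[
\sup_{t\le T}\|S^\eps_t\bar u-u(t)\|_1\le Ch+C\int_0^{T-h}E_\eps(t,h)\,dt .
\]
By Fatou's lemma it is enough to show that
\begin{equation}\label{cons}
\lim_{h\to0}\limsup_{\eps\to0}E_\eps(t,h)=0\qquad\text{for a.e. }t .
\end{equation}

Let $t$ be a Lebesgue point of $t\mapsto TV(u(t))$ at which (\ref{blow}) holds, with attainable fronts, for all $\xi$. Given $\alpha>0$, choose finitely many points $x_j$ such that the open intervals $I^j$ into which they divide $\R$ satisfy
\[
\sigma_j:=(|Du(t)|+\mu)(I^j)\le\alpha,\qquad\sum_j\mu(\cN\cap I^j)\le\alpha .
\]
By (\ref{blow}), (\ref{frozen}) and attainability, the intervals $|x-x_j|\le\beta h$ do not contribute to (\ref{cons}). It remains to consider the intervals $I^j_h$.

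Fix $j$. Extend $u(t)$ and $B$ outside $I^j$ by their inner limits at the endpoints, and restrict $\mu$ to $I^j$. Let $u^\eps_j$ be the solution of this modified viscous problem. By Lemma~\ref{loc}, $\|u^\eps_j(h)-S^\eps_hu(t)\|_{L^1(I^j_h)}\le C\eps$. Pick $y\in I^j$, put $\hat u=u(t,y)$ and $\hat A=B_u(y,\hat u)$, and write
\[
B(x,v)=B(x,\hat u)+\hat A(v-\hat u)+b(x,v).
\]
Then $|b_u(x,v)|\le K|v-\hat u|+\sigma_j$ and $|D_xb(\cdot,v)|\le|v-\hat u|\,\mu$. For $\eps\ge0$, let $V^\eps$ solve
\begin{equation}\label{flat}
V_t+\hat AV_x=\eps V_{xx}+g(\cdot,\hat u)\mu-D_xB(\cdot,\hat u)
\end{equation}
with the modified medium and datum. The matrix $\hat A$ is uniformly diagonalizable, with real nonzero eigenvalues. For $\lambda\neq0$ the functions $\int_0^h\Gamma_{\eps s}(x-\lambda s)\,ds$ converge in $L^1$ as $\eps\to0$. Hence $\|V^\eps(h)-V^0(h)\|_1\to0$.

By (\ref{bv}), $TV(u^\eps_j(s))+\sup|u^\eps_j(s)-\hat u|\le C\sigma_j$. So, by (\ref{chain}), $u^\eps_j$ solves (\ref{flat}) with an error of mass at most $C\sigma_j^2$ at each time. Duhamel's formula gives
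\begin{equation}\label{err1}
\|u^\eps_j(h)-V^\eps(h)\|_1\le Ch\sigma_j^2 .
\end{equation}
Likewise $u(t+s)$ solves (\ref{flat}) with $\eps=0$ on $I^j_s$, with error $-b(x,u)_x+(\tilde g-g(x,\hat u))\mu$. Put $o_j(s):=\sup_{I^j_s}|u(t+s)-\hat u|$. Integration along characteristics gives
\begin{equation}\label{err2}
\|u(t+h)-V^0(h)\|_{L^1(I^j_h)}\le C\int_0^h(o_j(s)+\alpha)\,(|Du(t+s)|+\mu)(I^j_s)\,ds+Ch\,\mu(\cN\cap I^j).
\end{equation}

We now estimate $o_j$. By lower semicontinuity and (\ref{blow}), for every $k$,
\begin{gather*}
\liminf_{s\to0}|Du(t+s)|(I^k_s)\ge|Du(t)|(I^k),\\
\liminf_{s\to0}|Du(t+s)|(]x_k-\beta s,x_k+\beta s[)\ge|Du(t)|(\{x_k\}).
\end{gather*}
For small $s$ these sets are disjoint. Subtracting all of them except $I^j_s$ from the total variation, we obtain
\[
|Du(t+s)|(I^j_s)\le\alpha+TV(u(t+s))-TV(u(t))+o(1).
\]
Since $u(t+s)\to u(t)$ in $L^1$, we also have $o_j(s)\le|Du(t+s)|(I^j_s)+\alpha+o(1)$. As $t$ is a Lebesgue point,
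\[
\limsup_{h\to0}\frac1h\int_0^h\max_jo_j(s)\,ds\le2\alpha .
\]
Summing (\ref{err1}) and (\ref{err2}) over $j$, we bound the upper limit in (\ref{cons}) by $C\alpha$. Since $\alpha$ is arbitrary, (\ref{cons}) follows.

\medskip\noindent{\sc Step 4.}
Let the medium and $\bar u$ be as in the theorem. By (\ref{bv}), (\ref{time}) and Helly's theorem, there is a sequence $\eps_k\to0$ such that $u_k(t):=S^{\eps_k}_t\bar u\to u(t)$ in $L^1_{\rm loc}$ for every $t$, and $u(t)\in\cV(C\delta_2)$. For fixed $t$, every subsequence has a further subsequence converging to $u(t)$ outside a countable set. Hence $g(x,u_k)\to g(x,u)$ in $L^1$ with respect to the nonatomic part of $\mu$. On $\cN$ we take a weak$^*$ limit of $g(x,u_k)$. Thus $u$ is a weak solution.

Let $U$ be the front of $u$ at $(t,\xi)$. By (\ref{locstab}), $S^{\eps_k}_hu(t)\to u(t+h)$ in $L^1_{\rm loc}$. So (\ref{blow}) and (\ref{frozen}) give $\limsup_k\eps_k\,\phi(h/\eps_k)=o(h)$. By Step 2, $U$ is attainable. By Step 3, $u$ satisfies (\ref{conv}), and it inherits the estimates of Theorem~\ref{main}.

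\medskip\noindent{\sc Step 5.}
We show that admissible fronts are attainable. In view of Step 3, this proves uniqueness.

Suppose first that there is $P\in\cV(\delta_1)$, with $P(\pm\infty)=u_\pm$, such that $P((x-ct)/\eps)$ solves the frozen viscous system. These solutions converge to $U$ in $L^1_{\rm loc}$ at every time, so $U$ is attainable by (\ref{locstab}). This covers (E2).

In case (E1), let $\mathcal Z$ be the set of zeros of $F\circ\gamma$. It is closed and contains the endpoints of the domain of $\gamma$, the first of which is $0$. On each gap $]a,b[$ of $\mathcal Z$, the curve $\gamma$ is a reparametrized complete orbit of $P'=F(P)$. So the front $(\gamma(a),\gamma(b),c)$ is attainable. Define
\[
W(y):=\gamma\big(\max(\mathcal Z\cap[0,y])\big)\quad(y\ge0),\qquad W(y):=u_-\quad(y<0).
\]
Then $W\in\cV(\delta_1)$ and $F(W)=0$. For every $\alpha>0$, $W((x-ct)/\alpha)$ is a weak solution of the frozen system, and its nonconstant fronts are those just considered. By Step 3 it is a vanishing viscosity limit. Its $L^1$ distance from $U$ is at most $C\alpha$ at all times. So (\ref{stab}) gives $\limsup_{\eps\to0}\eps\phi(1/\eps)\le C\alpha$, and $U$ is attainable.

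\medskip\noindent{\sc Step 6.}
It remains to show that an attainable front with $U(0)\in\cV(C\delta_2)$ is admissible, if $\delta_2$ is small. From now on $u(t):=S^{\xi,1}_tU(0)$.

Let $\xi\in\cN$. By the bound on the time variation in (\ref{bv}), $u(t,x)\to P(x)$ for every $x$ as $t\to\infty$. The function $P$ is continuous by equicontinuity, it belongs to $\cV(\delta_1)$, and it is a stationary solution of the frozen system. Thus $B(\xi_\pm,P)-P'$ equals a constant $b_\pm$ for $\pm x>0$, and
\[
b_\pm=B(\xi_\pm,P(\pm\infty)),\qquad b_+-b_-=g(\xi,P(0))\,\mu(\{\xi\}).
\]
Let $\psi$ be smooth, with $\psi=0$ for $x\le1$ and $\psi=1$ for $x\ge2$. Then
\[
\frac1T\int\psi\,(u(T)-u_+)\,dx=\frac1T\int_0^T\!\!\int\Big[\psi'\big(B(\xi_+,u)-B(\xi_+,u_+)\big)+\psi''u\Big]dx\,dt .
\]
As $T\to\infty$, the left-hand side tends to $0$ by attainability, and the right-hand side tends to $b_+-B(\xi_+,u_+)$. By injectivity $P(+\infty)=u_+$. In the same way $P(-\infty)=u_-$, and (E2) holds.

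\medskip\noindent{\sc Step 7.}
Let $\xi\notin\cN$. We may assume $u_-\ne u_+$. In coordinates moving with speed $c$ we have
\[
u_t+Z_x=0,\qquad Z:=F(u)-u_x .
\]
For $t\ge1$, interior parabolic estimates show that $u_x$ and $u_{xx}$ are bounded, and Theorem~\ref{main} gives $\|u_x\|_1+\|u_t\|_1\le C$. The inequality of Corollary~\ref{area} is unaffected by the change of coordinates, and holds with $\Psi=(u,Z)$. By a cut-off in $x$, it extends to bounded $\varphi$ with bounded derivatives which have compact support in time only.

Since $\phi(T)=o(T)$, we can choose $R=R(T)$ with $R=o(T)$ and $1+\sup_{[T,2T]}\phi=o(R)$. Take $0\le\vartheta\in C_c^\infty(]1,2[)$ with integral $1$, and $\psi\in C_c^\infty(\R)$ with $0\le\psi\le1=\psi(0)$. Define
\[
\langle h\rangle_T:=\frac1T\iint\vartheta(t/T)\,\psi(x/R)\,h\,dx\,dt,\qquad
\varphi:=\frac1T\,\vartheta(t/T)\int_0^x\psi(y/R)\,dy .
\]
Both $\|\varphi\|_\infty$ and $\iint|\varphi_tu_x|$ are $O(R/T)$. So Corollary~\ref{area} gives $\langle\chi(\varrho*\Psi)Z_x\rangle_T\to0$ as $T\to\infty$. The function $\Psi$ is bounded and Lipschitz in $x$, and $\langle|Z_x|\rangle_T\le C$. By uniform approximation,
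\begin{equation}\label{noflux}
\langle\chi(u,Z)\,Z_x\rangle_T\to0\qquad\text{for every continuous }\chi .
\end{equation}

Let $\chi_k\in C^1(\R^d)$ be supported in the ball of radius $1/k$, with $0\le\chi_k\le1=\chi_k(0)$, and let $\eta\in C^1(\R^d)$. For $t\in[T,2T]$ we have $\|u(t)-U(0)\|_1+\|Z(t)\|_1=o(R)$. An integration by parts therefore gives $\langle(\eta(u)\chi_k(Z))_x\rangle_T\to\eta(u_+)-\eta(u_-)$. By (\ref{noflux}),
\[
\langle\chi_k(Z)\,\nabla\eta(u)\cdot u_x\rangle_T\to\eta(u_+)-\eta(u_-).
\]
The functionals $\Theta\mapsto\langle\chi_k(Z)\,\Theta(u)\cdot u_x\rangle_T$ are vector measures on $\R^d$, of mass at most $C\delta_2$, supported in a fixed ball. Let $J$ be a weak$^*$ limit of them, taken first as $T\to\infty$ and then as $k\to\infty$. Since $|u_x-F(u)|\le1/k$ wherever $\chi_k(Z)\ne0$, we obtain
\begin{equation}\label{current}
\int\nabla\eta\cdot dJ=\eta(u_+)-\eta(u_-)\quad\forall\eta,\qquad\qquad
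J=\frac{F}{|F|}\,|J|\quad\text{on }\{F\ne0\}.
\end{equation}

We now use Smirnov's decomposition theorem \cite[Theorem C]{Smi}. It states that a finite vector measure whose divergence is a finite measure can be written as $J=J_0+\int J_\gamma\,d\pi(\gamma)$, where ${\rm div}\,J_0=0$, $J_\gamma$ is the integration along a simple oriented curve $\gamma$ of finite length, $\pi$ is a positive measure, and
\[
|J|=|J_0|+\int|J_\gamma|\,d\pi,\qquad|{\rm div}\,J|=\int|{\rm div}\,J_\gamma|\,d\pi .
\]
By (\ref{current}), $\pi$ is a probability measure, and $\pi$-almost every curve goes from $u_-$ to $u_+$ and has tangent $F/|F|$ where $F\ne0$. The mean length of these curves is at most $C\delta_2$. So one of them satisfies (E1), and the proof is complete.\qed

\bigskip
In the next corollaries we let the medium vary with the viscosity, and we remove the smallness of the total variation for short times.

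\begin{corollary}
In Theorem~\ref{limit} let $g=0$. Let $(B^k,0,\mu^k)\in\cM(\delta_2)$ satisfy $\int\|B^k(x,\cdot)-B(x,\cdot)\|_{C^1}dx\to0$, as is the case for the mollifications of $B$ in $x$. Then, for every sequence $\eps_k\to0$, the solutions with flux $B^k$, viscosity $\eps_k$ and datum $\bar u$ converge to the same limit $u$.
\end{corollary}

\begin{proof}
Combine (\ref{conv}) with (\ref{stab}), applied with the measure $\mu+\mu^k$.
\end{proof}

\begin{corollary}
Let $\mathcal K$ be a compact set of matrices with real, distinct and nonzero eigenvalues. There is $\delta>0$, depending only on $\mathcal K$ and $K$, with the following property. Let $(B,g,\mu)$ be any medium and $\bar u$ any $BV$ function with $B_u(x,\bar u(x))\in\mathcal K$ for all $x$. If all atoms of $\mu+|D\bar u|$ have mass less than $\delta$, then for some $T>0$ the family $S^\eps_t\bar u$ converges in the $L^1$ distance, uniformly for $t\in[0,T]$.
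\end{corollary}

\begin{proof}
Cover $\R$ with finitely many open intervals $I$ such that $(\mu+|D\bar u|)(I)<\delta$, and modify the problem outside each $I$ as in Step 3 above. After an affine change of unknown, Theorem~\ref{limit} applies to the modified problems; by compactness, finitely many reference matrices suffice for all of $\mathcal K$. Lemma~\ref{loc} holds with constants depending also on $\mu(\R)$ and $\sup|\bar u|$. It gives convergence on each $I_T$, and for small $T$ these intervals cover $\R$.
\end{proof}

\section{Comparison with other admissibility conditions}

In this section $g=0$. We first show that no entropy condition is needed at the jumps of the flux, in contrast with the resonant scalar case \cite{AKR}.

\begin{proposition}\label{RH}
Let the medium belong to $\cM(\delta_1)$ and let $\xi\in\cN$. If $|u_\pm|$ and $\mu(\{\xi\})$ are sufficiently small, then (E2) is equivalent to the Rankine--Hugoniot condition $B(\xi_+,u_+)=B(\xi_-,u_-)$.
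\end{proposition}

\begin{proof}
We only have to construct $P$. For $p=P-u_-$ the equation reads
\[
p'-\Lambda p=B(\xi_\pm,u_-+p)-B(\xi_-,u_-)-\Lambda p\qquad(\pm x>0).
\]
The right-hand side is $\theta$-Lipschitz in $p$ for $|p|\le\delta_1$. Its size at $p=0$ and its jump at $x=0$ are at most $\mu(\{\xi\})$. As in Lemma~\ref{gauge}, the contraction principle gives a solution with $|p|\le C\mu(\{\xi\})$. Subtracting the equations for $p$ and $p(\cdot+h)$ gives $\|p(\cdot+h)-p\|_1\le C|h|\,\mu(\{\xi\})$. Hence $P\in\cV(\delta_1)$. Its limits satisfy $B(\xi_\pm,P(\pm\infty))=B(\xi_\pm,u_\pm)$, so they equal $u_\pm$.
\end{proof}

Under the classical assumptions of Lax, admissibility reduces to a single inequality between measures, in the spirit of \cite{CDC}.

\begin{proposition}\label{entropy}
Let $B(x,u)=f(k(x),u)$, where $f$ is smooth near the origin of $\R^p\times\R^d$ and $f_u(0,0)=\Lambda$. Assume that each characteristic field is either genuinely nonlinear or linearly degenerate throughout this neighborhood. Let $\eta(k,u)$, $q(k,u)$ be smooth, with $q_u=\eta_uf_u$ and $\eta_{uu}>0$. There exist $\delta'>\delta>0$ such that, if $|k(-\infty)|+TV(k)\le\delta$ and $\bar u\in\cV(\delta)$, the vanishing viscosity limit is the only weak solution with datum $\bar u$ and values in $\cV(\delta')$ which satisfies, for some constant $M$,
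\begin{equation}\label{ent}
\eta(k,u)_t+q(k,u)_x\le M\,|Dk| .
\end{equation}
\end{proposition}

\begin{proof}
Here the constants depend on $f,\eta,q$, and we take $\mu=C|Dk|$. Let $u$ be a weak solution with values in $\cV(\delta')$. By Vol'pert's chain rule \cite[Theorem 3.96]{AFP} and the equation, the diffuse part of the left-hand side of (\ref{ent}) is $q_k-\eta_uf_k$ times the diffuse part of $Dk$. On the lines $x=\xi\in\cN$ the Rankine--Hugoniot condition holds. It implies (E2) by Proposition~\ref{RH}, and also $|u_+-u_-|\le C|Dk|(\{\xi\})$. So these two contributions are always bounded by $C|Dk|$.

The rest of the jump set is negligible for $dt\otimes|Dk|$, since almost all its time sections are countable. Hence (\ref{ent}) is equivalent to
\begin{equation}\label{diss}
q(k(\xi),u_+)-q(k(\xi),u_-)\le c\,\big[\eta(k(\xi),u_+)-\eta(k(\xi),u_-)\big]
\end{equation}
for a.e.\ $t$ and every front at a point $\xi\notin\cN$.

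Condition (E1) implies (\ref{diss}), because along $\gamma$ the function $q-c\eta-\eta_uF$ has derivative $-|F|\,\eta_{uu}(\gamma',\gamma')\le0$. Conversely, a small jump satisfying (\ref{diss}) is either a contact discontinuity or a Lax shock of a genuinely nonlinear field \cite[Sections 8.2 and 8.5]{Daf}. In the first case $u_-$ and $u_+$ are joined by an integral curve of the eigenvector, on which $F=0$. In the second case they are joined by an orbit of $P'=F(P)$ of length $O(|u_+-u_-|)$ (see \cite{Foy,MP} and \cite[Section 8.6]{Daf}). These local constructions are uniform for $k$ near $0$. So (E1) holds, and we conclude by Theorem~\ref{limit}.
\end{proof}

\section{Applications to heterogeneous continua}

The longitudinal motion of a composite elastic bar, with strain $v$, momentum $m$, density $\rho(x)>0$ and stress $\Sigma(x,v)$, is governed by
\[
v_t-\big(m/\rho(x)\big)_x=0,\qquad m_t-\Sigma(x,v)_x=0 .
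\]
If $\Sigma_v>0$, the speeds $\pm\sqrt{\Sigma_v/\rho}$ never vanish. Theorems~\ref{main} and~\ref{limit} apply whenever $\Sigma$ is uniformly $C^{1,1}$ in $v$, and $\rho$ and $\Sigma$ have small variation in $x$ in the sense of (A2). The stress may have inflection points, a case which is excluded in \cite{CGH}.

The shallow water equations over a bottom $b\in BV$, with unit gravity, are
\[
h_t+m_x=0,\qquad m_t+\big(m^2/h+h^2/2\big)_x=-h\,Db .
\]
Here $\mu=C|Db|$, and the theorems apply near every state with $h>0$ and $m^2\ne h^3$, provided that $TV(b)$ is small. At a step of the bottom the product $h\,Db$ has no meaning a priori, and (E2) gives the value selected by the viscosity in (\ref{visc}).

\begin{thebibliography}{99}

\bibitem{ADGG} Adimurthi, R. Dutta, S. S. Ghoshal and G. D. Veerappa Gowda, \emph{Existence and nonexistence of TV bounds for scalar conservation laws with discontinuous flux}, Comm. Pure Appl. Math. 64 (2011), 84--115.

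\bibitem{AGG} D. Amadori, L. Gosse and G. Guerra, \emph{Global BV entropy solutions and uniqueness for hyperbolic systems of balance laws}, Arch. Ration. Mech. Anal. 162 (2002), 327--366.

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{AKR} B. Andreianov, K. H. Karlsen and N. H. Risebro, \emph{A theory of $L^1$-dissipative solvers for scalar conservation laws with discontinuous flux}, Arch. Ration. Mech. Anal. 201 (2011), 27--86.

\bibitem{AP} E. Audusse and B. Perthame, \emph{Uniqueness for scalar conservation laws with discontinuous flux via adapted entropies}, Proc. Roy. Soc. Edinburgh Sect. A 135 (2005), 253--265.

\bibitem{BB} S. Bianchini and A. Bressan, \emph{Vanishing viscosity solutions of nonlinear hyperbolic systems}, Ann. of Math. 161 (2005), 223--342.

\bibitem{Bre} A. Bressan, \emph{The unique limit of the Glimm scheme}, Arch. Ration. Mech. Anal. 130 (1995), 205--230.

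\bibitem{BDL} A. Bressan and C. De Lellis, \emph{A remark on the uniqueness of solutions to hyperbolic conservation laws}, Arch. Ration. Mech. Anal. 247 (2023), 106.

\bibitem{BG} A. Bressan and G. Guerra, \emph{Unique solutions to hyperbolic conservation laws with a strictly convex entropy}, arXiv:2305.10737.

\bibitem{BGS} A. Bressan, G. Guerra and W. Shen, \emph{Vanishing viscosity solutions for conservation laws with regulated flux}, J. Differential Equations 266 (2019), 312--351.

\bibitem{Chr} C. Christoforou, \emph{Hyperbolic systems of balance laws via vanishing viscosity}, J. Differential Equations 221 (2006), 470--541.

\bibitem{CGH} R. M. Colombo, G. Guerra and Y. Holle, \emph{Well posedness and characterization of solutions to non conservative products in non homogeneous fluid dynamics equations}, arXiv:2304.00587.

\bibitem{Cop} W. A. Coppel, \emph{Dichotomies in Stability Theory}, Lecture Notes in Math. 629, Springer, 1978.

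\bibitem{CDC} G. Crasta and V. De Cicco, \emph{A chain rule formula in the space BV and applications to conservation laws}, SIAM J. Math. Anal. 43 (2011), 430--456.

\bibitem{CDC2} G. Crasta and V. De Cicco, \emph{Uniqueness for scalar conservation laws with divergence-measure flux}, arXiv:2612.44900.

\bibitem{CDD} G. Crasta, V. De Cicco and G. De Philippis, \emph{Kinetic formulation and uniqueness for scalar conservation laws with discontinuous flux}, Comm. Partial Differential Equations 40 (2015), 694--726.

\bibitem{Daf} C. M. Dafermos, \emph{Hyperbolic Conservation Laws in Continuum Physics}, 4th ed., Springer, 2016.

\bibitem{Foy} L. R. Foy, \emph{Steady state solutions of hyperbolic systems of conservation laws with viscosity terms}, Comm. Pure Appl. Math. 17 (1964), 177--188.

\bibitem{Goo} J. Goodman, \emph{Nonlinear asymptotic stability of viscous shock profiles for conservation laws}, Arch. Ration. Mech. Anal. 95 (1986), 325--344.

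\bibitem{GMS} G. Guerra, F. Marcellini and V. Schleper, \emph{Balance laws with integrable unbounded sources}, SIAM J. Math. Anal. 41 (2009), 1164--1189.

\bibitem{HJ} B. Haspot and A. Jana, \emph{Vanishing viscosity limit for $n\times n$ hyperbolic system of conservation laws in 1-d with nonlinear viscosity: Part-I Uniform BV estimates}, arXiv:2512.15620.

\bibitem{Liu} T.-P. Liu, \emph{Quasilinear hyperbolic systems}, Comm. Math. Phys. 68 (1979), 141--172.

\bibitem{MP} A. Majda and R. L. Pego, \emph{Stable viscosity matrices for systems of conservation laws}, J. Differential Equations 56 (1985), 229--262.

\bibitem{Mit} D. Mitrovi\'c, \emph{Multidimensional scalar conservation laws with discontinuous flux: well-posedness without non-degeneracy}, arXiv:2607.17310.

\bibitem{Smi} S. K. Smirnov, \emph{Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows}, St. Petersburg Math. J. 5 (1994), 841--867.

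\end{thebibliography}

\end{document}
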